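\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\mc}[1]{{\mathcal #1}}

\title[Boundary driven misanthrope processes]{Static large deviations of boundary driven misanthrope processes without particle-hole symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a large deviation principle, with an explicit rate function, for the stationary measure of asymmetric nearest neighbor misanthrope processes with bounded occupation numbers and strictly concave flux in contact with two reservoirs. Neither exact solvability nor particle-hole symmetry is assumed.
\end{abstract}

\maketitle

\section{Introduction}

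A lattice gas placed between two reservoirs settles into a stationary state which carries a current. The large deviation functional of that state plays the role of a free energy out of equilibrium (see \cite{Der}). It is usually nonlocal, and for asymmetric dynamics the rigorous derivations of a nonlocal functional that we know of all rest on exact solutions.

Derrida, Lebowitz and Speer \cite{DLS} found the functional of the open asymmetric simple exclusion process through the matrix product ansatz. Their formula was proved by Bryc and Zatitskii \cite{BZ} in the totally asymmetric case, and by Hegde and Yang \cite{HY} in the fan region of the partially asymmetric case. The latter paper also announces the shock region, where the stationary measure has since been studied in detail by Schmid and Yang \cite{SY}.

A second line of work starts from the dynamics. Jensen \cite{J} and Varadhan \cite{V} measured the cost of a trajectory by its entropy production (see also \cite{QT}), and Bodineau and Derrida \cite{BD} added boundary terms. Bahadoran \cite{B1} computed the quasi potential of such an action for a general concave flux, assuming that the flux is an even function of the chemical potential. He proposed the result as the static functional of particle systems with this symmetry. Two questions were left open: whether his functional is the rate function of these systems, for which no exact solution is known in general, and what replaces it when the symmetry fails.

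We answer both questions for nearest neighbor misanthrope processes with strictly concave flux. Under the symmetry we obtain Bahadoran's functional. Without it, his expression remains valid in the fan regime but not in the shock regime. The correct formula there involves a conjugation of intervals of densities, which does not reduce to a conjugation of single densities. For the exclusion process we recover the formula of \cite{DLS}, and we claim no novelty in that case.

The plan comes from Farfan \cite{F}, who completed and extended the Freidlin--Wentzell argument of \cite{FW,BG} for symmetric exclusion processes. His idea is to control trajectories of unbounded duration by two facts. A long trajectory of bounded cost has to approach the stationary profile in a sense stronger than weak convergence, and the static cost is continuous there in that stronger sense. As in \cite{F}, the useful trajectories are obtained by reversing time.

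In our setting there is no dynamical large deviation principle to start from, and no diffusion to provide strong convergence. We first use an exact time reversal to split the static cost into the equilibrium entropy and a remainder. Only the entropy needs a strong topology. The remainder is a Lipschitz and monotone function of the height profile, so it is enough for long trajectories to approach a stationary profile from one side. We prove that they do, using local estimates which all come from one exponential identity. This identity is of the kind found by Rains \cite{R} and developed in \cite{EJS,LS} for solvable models. The time reversal is of the type in \cite{LSp}, and Subsection \ref{sstip} borrows from weak KAM theory the idea of following a calibrated curve.

The proof also gives the exponential order of the probability of every single configuration.

\section{Notation and Results}

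\subsection{Boundary driven misanthrope processes}

Fix an integer $K\ge1$, a number $p\in(1/2,1]$ and rates $c:\{0,\dots,K\}^2\to[0,\infty)$ satisfying the conditions of \cite{C}:
\begin{itemize}
\item[(C1)] $c(n,n')>0$ if and only if $n>0$ and $n'<K$; moreover $c$ is nondecreasing in $n$ and nonincreasing in $n'$.
\item[(C2)] There are weights $\nu(n)>0$ such that $\nu(n+1)\nu(n')c(n+1,n')$ is symmetric in $n,n'\in\{0,\dots,K-1\}$.
\item[(C3)] There is a function $g$ such that $c(n,n')-c(n',n)=g(n)-g(n')$.
\end{itemize}
Let $\Phi(\theta)=\log\sum_n\nu(n)e^{\theta n}$. For $0<r<K$, let $\theta(r)$ solve $\Phi'(\theta)=r$, and let $\nu_r(n)=\nu(n)e^{\theta(r)n-\Phi(\theta(r))}$. Integrals over densities are taken against the measure $d\theta=\theta'(r)dr$ on $(0,K)$. The entropy and the relative entropy are
$$
s(\rho)=\sup_\theta\{\theta\rho-\Phi(\theta)\}\,,\qquad s(\rho|r)=s(\rho)-\theta(r)\rho+\Phi(\theta(r))\,.
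$$
The flux is $J(r)=(2p-1)\sum_{n,n'}c(n,n')\nu_r(n)\nu_r(n')$, with $J(0)=J(K)=0$. We assume that
\begin{itemize}
\item[(C4)] $J$ is strictly concave on $[0,K]$.
\end{itemize}

Fix reservoir densities $\rho_a,\rho_b\in(0,K)$ and write $\theta_a=\theta(\rho_a)$, $\theta_b=\theta(\rho_b)$. Configurations are elements $\eta$ of $\{0,\dots,K\}^{\{1,\dots,N\}}$. For $0\le x\le N$, a particle jumps from $x$ to $x+1$ at rate $p\,c(\eta(x),\eta(x+1))$, and from $x+1$ to $x$ at rate $(1-p)c(\eta(x+1),\eta(x))$. Sites $0$ and $N+1$ are the reservoirs: in the rates, $\eta(0)$ is averaged over $\nu_{\rho_a}$ and $\eta(N+1)$ over $\nu_{\rho_b}$. The process is irreducible, and we denote its stationary measure by $\mu_N$. When $\rho_a=\rho_b$ this is a product measure, and we exclude that case from the theorem.

\subsection{Stationary profiles}

Let $r_*$ be the maximizer of $J$. Let $\hat r$ be the density on the other side of $r_*$ with $J(\hat r)=J(r)$, and $\hat r_*=r_*$.

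In the \emph{fan regime} $\rho_a>\rho_b$, the stationary profile is the constant $\bar\rho$ which maximizes $J$ on $[\rho_b,\rho_a]$. In the \emph{shock regime} $\rho_a<\rho_b$, the stationary profiles are the steps $\rho_a{\bf 1}_{[0,z]}+\rho_b{\bf 1}_{(z,1]}$. Here $z=1$ if $J(\rho_a)<J(\rho_b)$, $z=0$ if $J(\rho_a)>J(\rho_b)$, and $z$ is arbitrary on the \emph{coexistence line} $J(\rho_a)=J(\rho_b)$. These profiles describe the hydrostatic behavior \cite{B2}, a fact which we shall not use.

\subsection{Static large deviations}

Let $\mc M$ be the compact space of measurable profiles $\rho:[0,1]\to[0,K]$ with the weak topology, which is that of uniform convergence of primitives. Set $\rho^\eta(y)=\eta(\lceil Ny\rceil)$.

In the fan regime, define
\begin{equation}\label{Sfan}
S(\rho)=\sup_F\int_0^1\big\{s(\rho(y)|F(y))+k(F(y))\big\}\,dy\,,\qquad
k(F)=\int_{\bar\rho}^F(\hat r-r)\,d\theta\,,
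\end{equation}
where the supremum is over nonincreasing functions $F:[0,1]\to[\rho_b,\rho_a]$.

In the shock regime, let $\kappa=\theta_b-\theta_a$. A \emph{window} is an interval $[r_1,r_2]\subset(0,K)$ with $\theta(r_2)-\theta(r_1)=\kappa$. As it slides to the right, its mean $u=\kappa^{-1}\int_{r_1}^{r_2}r\,d\theta$ increases from $0$ to $K$, so we label windows by $u$. Let $\ell_u$ be the affine function equal to $J$ at $r_1$ and $r_2$, and set
$$
v(u)=-\ell_u'\,,\qquad \Theta(u)=\int_{r_1}^{r_2}J\,d\theta\,.
$$
By (C4), $v$ is strictly increasing. The function $\Theta$ increases where $v<0$, decreases where $v>0$, and tends to $0$ at both ends. Let $m$ be the mean of the window $[\rho_a,\rho_b]$. Let $\hat m$ be the other solution of $\Theta(\hat m)=\Theta(m)$, with $\hat m=m$ on the coexistence line. The number
$$
\sigma=\kappa(\hat m-m)
$$
has the sign of $J(\rho_b)-J(\rho_a)$. Define
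\begin{equation}\label{Sshock}
S(\rho)=\min_{0\le z\le1}\Big\{\int_0^z s(\rho|\rho_a)\,dy+\int_z^1s(\rho|\rho_b)\,dy+(1-z)\sigma^++z\sigma^-\Big\}\,.
\end{equation}

\begin{theorem}\label{main}
Assume {\rm(C1)--(C4)} and $\rho_a\ne\rho_b$. The law of $\rho^\eta$ under $\mu_N$ satisfies a large deviation principle on $\mc M$ with speed $N$ and rate function $S$. That is, for $\mc C$ closed and $\mc O$ open,
$$
\limsup_{N\to\infty}\frac1N\log\mu_N(\rho^\eta\in\mc C)\le-\inf_{\mc C}S\,,\qquad
\liminf_{N\to\infty}\frac1N\log\mu_N(\rho^\eta\in\mc O)\ge-\inf_{\mc O}S\,.
$$
Moreover, $E(\rho)=S(\rho)-\int_0^1s(\rho)\,dy$ is continuous on $\mc M$, and
\begin{equation}\label{point}
\lim_{N\to\infty}\max_\eta\Big|\frac1N\log\frac{\mu_N(\eta)}{\prod_x\nu(\eta(x))}+E(\rho^\eta)\Big|=0\,.
\end{equation}
\end{theorem}

The symmetry assumed in \cite{B1} is that $\theta(r)+\theta(\hat r)$ is constant. The functional of that paper is \eqref{Sfan} in the fan regime. In the shock regime it is \eqref{Sshock} with $\sigma$ replaced by $\sigma_0=\int_{\rho_a}^{\rho_b}(\hat r-r)\,d\theta$. Under the symmetry the window $\hat m$ is $[\hat\rho_b,\hat\rho_a]$, and $\sigma=\sigma_0$. In general, along the coexistence line $\rho_b=\hat\rho_a$ we have $\sigma=0$, whereas
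$$
\frac{d\sigma_0}{d\rho_a}=(\rho_a-\hat\rho_a)\,\frac{d}{d\rho_a}\big\{\theta(\rho_a)+\theta(\hat\rho_a)\big\}\,.
$$
Hence $\sigma=\sigma_0$ for all $\rho_a<\rho_b$ if and only if the symmetry holds.

The partial exclusion rates $c(n,n')=n(K-n')$ satisfy (C1)--(C4) and the symmetry. For an example without it, take $K=2$ and
$$
c(1,0)=\alpha\,,\quad c(2,1)=\beta\,,\quad c(2,0)=\alpha+\beta\,,\quad c(1,1)=1\,,
$$
with $\alpha\neq\beta$ close to $2$. Then $\nu=(1,1,\nu_2)$ with $\nu_2=1/(\alpha+\beta)$, and, in terms of $\zeta=e^\theta$,
$$
J=(2p-1)\,\frac{\zeta(\alpha+2\zeta+\beta\nu_2\zeta^2)}{(1+\zeta+\nu_2\zeta^2)^2}\,.
$$
For $\alpha=\beta=2$ this equals $(2p-1)r(2-r)$, so (C4) holds nearby. If $J$ were invariant under $\zeta\mapsto\zeta_0^2/\zeta$, its poles would force $\zeta_0^2=1/\nu_2$, and its behavior at $0$ and $\infty$ would then force $\alpha=\beta$.

\section{The Reversed Process}

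In this section $\rho_a,\rho_b\in(0,K)$ are arbitrary. Set
$$
\lambda=\theta_a-\theta_b\,,\qquad\Lambda=\int_{\rho_b}^{\rho_a}J\,d\theta\,.
$$
In the shock regime, $\lambda=-\kappa$ and $\Lambda=-\Theta(m)$.

\subsection{Heights and clocks}

A height function is a map $H:\{0,\dots,N\}\to\bb Z$ whose increments $\eta(x)=H(x)-H(x-1)$ form a configuration. We lift the dynamics to heights: a jump from $x$ to $x+1$ lowers $H(x)$ by one, and a jump from $x+1$ to $x$ raises it by one. Let $P_t^{\to}$ be the resulting transition kernel.

The \emph{reversed process} $H_t$ is obtained by exchanging $p$ and $1-p$. Thus $H(x)$ goes up at rate $p\,c(\eta(x+1),\eta(x))$ and down at rate $(1-p)c(\eta(x),\eta(x+1))$. From now on $P_t$, $\bb P$ and $\bb E$ refer to this process. Its version with reservoir densities $r$ on the left and $r'$ on the right is called the $(r,r')$-process.

We construct all these processes from the same clocks. Each $x\in\{0,\dots,N\}$ carries an up clock and a down clock. These are independent Poisson processes of rate $B=\max c$, with uniform marks in $[0,B]$. A ring produces a jump when its mark is below the current rate.

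\begin{lemma}\label{mono}
$H_t$ is a nondecreasing function of $H_0$ and of $\rho_b$, and a nonincreasing function of $\rho_a$. It does not decrease when an up ring is added or a down ring is removed. Two copies with the same reservoirs satisfy $\|H_t-H_t'\|_\infty\le\|H_0-H_0'\|_\infty$.
\end{lemma}

\begin{proof}
Suppose that $H\le H'$, with reservoirs ordered accordingly, and that $H(x)=H'(x)$. By (C1), and since $\nu_r$ increases stochastically with $r$, the up rate at $x$ is at least as large for $H'$ as for $H$, and the down rate is at most as large. So every ring preserves the order, which gives the first two assertions. The third follows because the dynamics commutes with the addition of constants.
\end{proof}

The value $H_t(x)$ can be influenced from a distance $n$ only through a \emph{chain} of rings at $n$ consecutive sites and at increasing times. A Poisson tail bound gives \emph{finite speed of propagation}: for every $M$ there is $C=C(M)\geq 1$, which we may take as large as we wish, such that for large $t$ a chain of length $Ct-2$ reaches $x$ within time $t$ with probability at most $e^{-Mt}$.

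\subsection{Exact identities}

Give a height function the weight
$$
\Pi(H)=e^{\theta_bH(N)-\theta_aH(0)}\prod_{x=1}^N\nu(\eta(x))\,.
$$

\begin{lemma}\label{rev}
$\Pi(H)P^\to_t(H,H')=e^{-\Lambda t}\,\Pi(H')P_t(H',H)$.
\end{lemma}

\begin{proof}
By (C2), $\Pi(H)$ times the original rate of a jump $H\to H'$ equals $\Pi(H')$ times the reversed rate of $H'\to H$. At the two boundaries, sum (C2) against $e^{\theta_an}$, respectively $e^{\theta_bn}$.

It remains to compare holding rates. By (C3), the total original rate minus the total reversed rate telescopes to the constant $(2p-1)\{\nu_{\rho_a}(g)-\nu_{\rho_b}(g)\}$. Let $n,n'$ be independent with law $\nu_r$. Multiplying (C3) by $n$ and averaging gives
$$
\frac{d}{d\theta}\nu_r(g)={\rm Cov}(g(n),n)=\langle c(n,n')(n-n')\rangle=\langle c(n,n')\rangle\,,
$$
where the last equality holds because, by (C2), $n-1$ and $n'$ are exchangeable under the weight $c(n,n')$. The constant is therefore $\Lambda$, and we conclude by comparing the densities of a trajectory and of its reversal.
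\end{proof}

\begin{corollary}\label{eigen}
The function $f_N(H)=\mu_N(\eta)/\Pi(H)$ satisfies
$$
P_tf_N=e^{\Lambda t}f_N\,,\qquad f_N(H+1)=e^\lambda f_N(H)\,.
$$
It is nondecreasing if $\lambda>0$ and nonincreasing if $\lambda<0$. In particular, $\log f_N$ is $|\lambda|$-Lipschitz for the uniform norm.
\end{corollary}

\begin{proof}
Stationarity reads $\sum_H\Pi(H)f_N(H)P^\to_t(H,H')=\Pi(H')f_N(H')$, and Lemma \ref{rev} gives the first identity. The second is clear. On the finite dimensional space of functions satisfying the second identity, $P_t$ is an irreducible positive semigroup. By the Perron--Frobenius theorem, $e^{-\Lambda t}\bb E_H[e^{\lambda H_t(0)}]$ converges to a positive multiple of $f_N(H)$. Monotonicity now follows from Lemma \ref{mono}.
\end{proof}

Let $\nu^z$ be the law of the height function with $H(z)=0$ and independent increments, distributed as $\nu_{\rho_a}$ at sites $x\le z$ and as $\nu_{\rho_b}$ at sites $x>z$.

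\begin{corollary}\label{expid}
For all sites $x,z$ and every function $F$ of the increments,
$$
\bb E_{\nu^z}\big[e^{\lambda H_t(x)}F(H_t)\big]=\nu^x(F)\,\exp\int_{\rho_b}^{\rho_a}\big\{tJ(r)+(x-z)r\big\}\,d\theta\,.
$$
\end{corollary}

\begin{proof}
The restriction of $\Pi$ to $\{H(z)=0\}$ is $Z_z\nu^z$, where $Z_z=e^{z\Phi(\theta_a)+(N-z)\Phi(\theta_b)}$. Subtract $H_t(x)$ from the whole trajectory. Then $Z_z$ times the left hand side becomes
$$
\sum_{H:\,H(x)=0}\,\sum_{H'}\Pi(H')P_t(H',H)F(H)=e^{\Lambda t}Z_x\,\nu^x(F)\,,
$$
by Lemma \ref{rev}. Finally, $\Phi(\theta_a)-\Phi(\theta_b)=\int_{\rho_b}^{\rho_a}r\,d\theta$.
\end{proof}

Let $\mc H$ be the set of Lipschitz functions $h$ on $[0,1]$ with $0\le h'\le K$, under the uniform norm. Put $h^N(t,y)=H_{tN}(Ny)/N$, interpolated linearly in $y$, and write $h_t=h(t,\cdot)$ for any trajectory $h$. To start from $h\in\mc H$ means to take $H_0(x)=\lfloor Nh(x/N)\rfloor$.

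\begin{lemma}\label{lln}
For the $(r,r)$-process started from the line $ry$, the profile $h^N_t$ converges in probability to $ry+tJ(r)$.
\end{lemma}

\begin{proof}
By Lemma \ref{mono} we may start from $\nu^0$. By Corollary \ref{expid}, the increments are then i.i.d.\ at all times, so it is enough to follow the spatial average of $H$. Its drift has mean $J(r)$ and variance $O(1/N)$ at each time, and its martingale part has bounded variance at time $tN$.
\end{proof}

\section{The Rate Functions}

The results of Subsections \ref{ssI}--\ref{sslow} will be applied to several pairs of reservoir densities.

\subsection{The functional $I_T$}\label{ssI}

Consider bounded trajectories $h:[0,T]\to\mc H$ under the uniform norm. Let $\mc P_T$ be the set of those which are $3B$-Lipschitz in time. For $h\in\mc P_T$, define
$$
I_T(h)=-\lim_{\varepsilon\downarrow0}\limsup_{N\to\infty}\frac1N\log\sup_{H_0}\bb P_{H_0}\big[\|h^N-h\|_\infty<\varepsilon\big]\,.
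$$
This functional is lower semicontinuous. We do not compute it, and only need lower bounds on it.

\begin{lemma}\label{laplace}
Assume that the initial profiles $h^N_0$, possibly random, are uniformly bounded and satisfy a large deviation upper bound with a lower semicontinuous rate function $I_0$. For every Lipschitz functional $F$ and every closed set $\mc C$ of trajectories,
$$
\limsup_{N\to\infty}\frac1N\log\bb E\big[e^{NF(h^N)};h^N\in\mc C\big]\le\sup_{h\in\mc C\cap\mc P_T}\big\{F(h)-I_0(h_0)-I_T(h)\big\}\,.
$$
The supremum is attained when it is finite.
\end{lemma}

\begin{proof}
Divide $[0,T]\times[0,1]$ into small rectangles. Except with probability exponentially small in $N^2$, the number of rings in each of them is at most $3/2$ times its mean. A ring moves one height by at most one, and heights are $K$-Lipschitz in space. So $|h^N(t,y)-h^N(t',y)|\le3B|t-t'|+\varepsilon$ for all $t,t',y$, if the rectangles are small enough. Then $\inf_{t'}\{h^N(t',y)+3B|t-t'|\}$ is an element of $\mc P_T$ within $\varepsilon$ of $h^N$.

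Next, $N\|h^N-h^N_0\|_\infty$ is at most the largest number of rings at one site, whose exponential moments are $e^{O(N)}$. By the Schwarz inequality, superexponentially rare events do not contribute to the expectation. It remains to cover a compact subset of $\mc P_T$ by finitely many small balls.
\end{proof}

Given $M$ and $C=C(M)$, a \emph{box} is a subset of $[0,T]\times[0,1]$ of the form
$$
Q(t,x,\delta)=(t-\delta,t]\times\{y\in[0,1]:|y-x|<C\delta\}\,.
$$
Its \emph{base} is the closure of its spatial interval, taken at time $t-\delta$. Different boxes may use different values of $M$.

We call $q$ a \emph{price} of a box for $h$ if the following holds. For every $\varepsilon>0$ there are $\varepsilon'>0$ and events $A_N$, determined by the rings in the box dilated by $N$, such that $\bb P(A_N)\le e^{-N(q-\varepsilon)}$ for large $N$, and such that $\|h^N-h\|_\infty<\varepsilon'$ implies $A_N$. By independence,
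\begin{equation}\label{sum}
I_T(h)\ge\sum_iq_i\qquad\text{if the $q_i$ are prices of finitely many disjoint boxes.}
\end{equation}

\begin{lemma}\label{price}
Let $Q=Q(t,x,\delta)$, let $z$ be a point of its base, let $a\in\bb R$ and $0<r_1<r_2<K$, and set
$$
q=\int_{r_1}^{r_2}\big\{a+\delta J(r)+(x-z)r-h(t,x)\big\}\,d\theta\,.
$$
\begin{itemize}
\item[(a)] Assume that $h\ge a+\max_ir_i(y-z)$ on the base, that $r_1\ge\rho_a$ if $Q$ meets $\{y=0\}$, and that $r_2\le\rho_b$ if $Q$ meets $\{y=1\}$. Then $\min\{q,M\delta\}$ is a price of $Q$.
\item[(b)] Assume that $h\le a+\min_ir_i(y-z)$ on the base, that $r_2\le\rho_a$ if $Q$ meets $\{y=0\}$, and that $r_1\ge\rho_b$ if $Q$ meets $\{y=1\}$. Then $\min\{-q,M\delta\}$ is a price of $Q$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), start the $(r_1,r_2)$-process at macroscopic time $t-\delta$ from $a+\max_ir_i(y-z)$. Up to the constant $a$, this profile is the typical one under the corresponding law $\nu^{\lfloor zN\rfloor}$. So, by Lemma \ref{mono}, Corollary \ref{expid} and Chebyshev's inequality, its height at $(t,x)$ is below $h(t,x)+3\varepsilon'$ with probability at most $\exp\{-N(q-O(\varepsilon'))+o(N)\}$.

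Let $A_N$ be the event that either this deviation occurs when only the rings in $Q$ are used, or a chain in $Q$ joins $x$ to a lateral side of $Q$ lying inside the system. In the absence of such a chain, heights at $(t,x)$ depend only on the base and on the rings in $Q$. By Lemma \ref{mono}, $\|h^N-h\|_\infty<\varepsilon'$ therefore implies $A_N$. Finite speed of propagation completes the bound on $\bb P(A_N)$. For (b), use the $(r_2,r_1)$-process.
\end{proof}

\begin{lemma}\label{sub}
If $I_T(h)<\infty$, then $\partial_th\le J(\partial_yh)$ almost everywhere. Consequently, for $0<r<K$, the function $h-ry-tJ(r)$ is nonincreasing along every segment of velocity $-J'(r)$ in $[0,T]\times[0,1]$.
\end{lemma}

\begin{proof}
Take $M=1$. Let $(t,x)$ be an interior point of differentiability at which $\partial_th>J(\partial_yh)$. Apply Lemma \ref{price}(b) with $z=x$ and with $r_1<r_2$ within $\alpha$ of $\partial_yh$. We may take $a=h(t,x)-\delta\,\partial_th+C\alpha\delta+o(\delta)$. If $\alpha$ is small, all small boxes $Q(t,x,\delta)$ then have price $\gamma\delta$, for some $\gamma>0$.

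If such points form a set of positive measure, then so do those with a common $\gamma$. For every $\delta_0>0$, Vitali's covering theorem gives finitely many disjoint boxes of this kind with $\delta_i\le\delta_0$ and with $\sum\delta_i^2$ bounded below independently of $\delta_0$. By \eqref{sum}, $I_T(h)=\infty$.

For almost every segment, the second assertion follows from the inequality $J(\partial_yh)\le J(r)+J'(r)(\partial_yh-r)$. It extends to all segments by continuity.
\end{proof}

We call these segments $r$-\emph{characteristics}. Write $j_a(t)=\partial_th(t,0)$ and $j_b(t)=\partial_th(t,1)$. Taking $r=r_*$ shows that $j_a,j_b\le J(r_*)$ when $I_T(h)<\infty$. Define the boundary costs (compare \cite{BD,B1})
$$
i_a(j)=\int_{\{r_*<r<\rho_a\}}(j-J(r))^+\,d\theta\,,\qquad
i_b(j)=\int_{\{\rho_b<r<r_*\}}(j-J(r))^+\,d\theta\,.
$$

\begin{lemma}\label{bdry}
$I_T(h)\ge\int_0^T\{i_a(j_a)+i_b(j_b)\}\,dt$.
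\end{lemma}

\begin{proof}
Assume $I_T(h)<\infty$. Let $t\in(0,T)$ be a time at which $j_a$ exists and $i_a(j_a)>0$. Choose $r\in(r_*,\rho_a)$ with $J(r)<j_a(t)$. The $r$-characteristic through $(t,y)$ left the boundary at time $t-\tau$, where $\tau=y/|J'(r)|$. Hence, for small $y$,
$$
h(t,y)\le h(t-\tau,0)+\tau J(r)+ry\le h(t,0)+ry\,.
$$
Apply Lemma \ref{price}(b) with $z=x=0$, $r_1=r$, $r_2=\rho_a$ and $M$ large. It gives $Q(t+\delta,0,\delta)$ the price $\delta\int_r^{\rho_a}(j_a(t)-J)\,d\theta+o(\delta)$, and this integral can be made arbitrarily close to $i_a(j_a(t))$. The right boundary is treated in the same way. We conclude by Vitali's theorem in the time variable and \eqref{sum}.
\end{proof}

\begin{lemma}\label{touch}
Let $t>0$, and assume that no small box $Q(t,x,\delta)$ has a positive price for $h$. Let $\beta$ be a $C^1$ function which equals $h$ at $(t,x)$ and lies below $h$ at nearby points with earlier times. Assume that $r=\partial_y\beta(t,x)$ belongs to $(0,K)$, with $r\ge\rho_a$ if $x=0$ and $r\le\rho_b$ if $x=1$. Then $\partial_t\beta(t,x)\ge J(r)$.
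\end{lemma}

\begin{proof}
Apply Lemma \ref{price}(a) with $z=x$ and $r_1<r_2$ within $\alpha$ of $r$, taking $r_1=r$ if $x=0$ and $r_2=r$ if $x=1$. We get $q=\delta\int_{r_1}^{r_2}(J-\partial_t\beta-C\alpha)\,d\theta+o(\delta)$. If $\partial_t\beta<J(r)$, this is positive for small $\alpha$ and $\delta$.
\end{proof}

\subsection{The cost of holding down a minimum}\label{sstip}

For $h\in\mc H$, let
$$
L_u(h)=\min_{0\le y\le1}\{h(y)-uy\}\,.
$$
The next result is the main estimate in the shock regime.

\begin{proposition}\label{tip}
Let $\rho_a<\rho_b$, and let $u$ belong to the closed interval with endpoints $m$ and $\hat m$. For $h\in\mc P_T$, write $L(t)=L_u(h_t)$. Then
\begin{equation}\label{tipineq}
I_T(h)\ge\kappa\{L(0)-L(T)\}-\Lambda T\,.
\end{equation}
Assume that equality holds, and let $y_T$ minimize $h_T-uy$. Then there is a Lipschitz curve $y(t)$ of minimizers of $h_t-uy$, with $y(T)=y_T$, such that no box at positive distance from the curve has a positive price. Moreover, for almost every $t$, one of the following holds:
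\begin{itemize}
\item[(i)] $0<y(t)<1$, $\Theta(u)=\Theta(m)$, $y'(t)=v(u)$ and $L'(t)=\ell_u(u)$;
\item[(ii)] $y(t)=0$ and $L'(t)=J(\rho_b)\le J(\rho_a)$;
\item[(iii)] $y(t)=1$ and $L'(t)=J(\rho_a)\le J(\rho_b)$.
\end{itemize}
\end{proposition}

\begin{proof}
We first prove \eqref{tipineq} with an implicit constant $G$ in place of $\Lambda$. We then show that $G\le\Lambda$ by examining a trajectory for which equality holds.

\smallskip\noindent{\it Step 1: the constant $G$.}
For the system of size $N$ started from $H_0(x)=\lfloor ux\rfloor$, let
$$
A(t,N)=\max_x\log\bb E\big[e^{-\kappa(H_t(x)-ux)}\big]\,.
$$
Counting the rings at $x$ shows that $|A(t,N)|\le C_1(t+1)$, and that changing $t$ by at most one changes $A$ by $O(1)$. Fix $M$ large in terms of $B$ and $\kappa$, and let $C=C(M)$ and $\tau_0=1/(4C)$.

If $N,N'\ge3Ct$, every site of one system has a counterpart in the other with an identical $Ct$-neighborhood, reservoirs included. By finite speed of propagation and the Schwarz inequality, $A(t,N)-A(t,N')=O(1)$. It follows that
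$$
G=\limsup_{N\to\infty}\frac{A(\tau N,N)}{\tau N}
$$
does not depend on $\tau\in(0,\tau_0]$.

Write $X(t,y)=h(t,y)-uy$. Repeat the proof of Lemma \ref{price}, with the process started from a line of slope $u$ as the comparison process. We find that, for $\delta\le\tau_0$, the box $Q(t,x,\delta)$ has the price
\begin{equation}\label{Gprice}
\kappa\big\{\min_{\rm base}X-X(t,x)\big\}-G\delta\,.
\end{equation}
No truncation is needed, as this number is at most $(3B\kappa+C_1)\delta\le M\delta$.

Start from a minimizer at time $T$ and pile up boxes backwards in time, centering each one at a minimizer of $X$ on the base of the previous one. The prices telescope, and \eqref{sum} gives
\begin{equation}\label{Gineq}
I_T(h)\ge\kappa\{L(0)-L(T)\}-GT\,.
\end{equation}
Call $h$ \emph{extremal} if equality holds in \eqref{Gineq}. Lemma \ref{laplace}, applied to $F(h)=-\kappa L_u(h_{\tau_0})$ with initial profile $uy$, shows that an extremal trajectory exists for $T=\tau_0$.

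\smallskip\noindent{\it Step 2: the curve.}
Let $h$ be extremal. Build the pile of boxes from $(T,y_T)$ with $\delta=2^{-n}T$, and let $y^n$ be the $C$-Lipschitz polygonal line through their centers. At any time $t$ of the grid, $y^n(t)$ minimizes $X(t,\cdot)$ over all of $[0,1]$. Otherwise, restarting the pile from a true minimizer at time $t$ would improve \eqref{Gineq}. Along a subsequence, $y^n$ converges to a Lipschitz curve $y$ of minimizers.

A box at positive distance from this curve is disjoint from the pile for large $n$ in the subsequence. By extremality it has no positive price. Similarly, using piles on $[0,t]$ and on $[t+\delta,T]$, we see that
\begin{equation}\label{slab}
q\le\kappa\{L(t)-L(t+\delta)\}-G\delta
\end{equation}
for every price $q$ of a box contained in $(t,t+\delta]\times[0,1]$, including $q=0$.

\smallskip\noindent{\it Step 3: the shape of $h$ near the curve.}
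Let $t_0\in(0,T)$ be a point of differentiability of $y$ and $L$. Set
$$
y_0=y(t_0)\,,\quad v=y'(t_0)\,,\quad\gamma=L'(t_0)\,,\quad\ell(r)=\gamma+(u-r)v\,.
$$
Note that $v=0$ if $y_0\in\{0,1\}$. If $\gamma\ge J(u)$, then \eqref{slab} with $q=0$ and Jensen's inequality give
\begin{equation}\label{easy}
G\le-\kappa J(u)<-\Theta(u)\le-\Theta(m)=\Lambda\,.
\end{equation}
Assume now that $\gamma<J(u)$, so that $\mc U=\{r\in(0,K):J(r)>\ell(r)\}$ is an open interval containing $u$. We claim that, for every $r\in\mc U$,
\begin{equation}\label{vshape}
h(t_0,y_0+z)\ge h(t_0,y_0)+rz-o(|z|)\qquad\text{as }z\to0\,.
\end{equation}
This is clear when $(r-u)z\le0$. We treat the case $r>u$, $z>0$; the case $r<u$, $z<0$ is symmetric.

Choose a nonnegative $\chi\in C^1[0,1]$ which vanishes at $0$ and $1$, has slope $r-u$ on some interval $[0,z_0]$, and satisfies $u+\chi'\in\mc U$ everywhere. There is $\alpha>0$ such that $J-\ell\ge2\alpha$ on the range of $u+\xi\chi'$, for all $\xi\in[0,1]$. Let $\tau=\|\chi\|_\infty/\alpha$ and $0<\varepsilon<z_0$. Write $z=y-y_0-v(t-t_0)$, and consider on the region $t_0-\tau\delta\le t\le t_0$, $\varepsilon\delta\le z\le\delta$ the function
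$$
\beta=uy+L(t_0)+\gamma(t-t_0)+\Big(1+\frac{t-t_0}{\tau\delta}\Big)\delta\chi(z/\delta)-(K+1)\varepsilon\delta\,.
$$
It satisfies $\partial_t\beta\le\ell(\partial_y\beta)+\alpha<J(\partial_y\beta)$.

For small $\delta$, the region avoids the curve and the boundaries of the system. On its bottom and on its lateral sides, $\beta<uy+L(t)\le h$. By Lemma \ref{touch} there is no first time at which $\beta$ touches $h$, so $\beta<h$ at time $t_0$. Evaluating at $z=z_0\delta$ and letting $\varepsilon\downarrow0$ proves \eqref{vshape}.

\smallskip\noindent{\it Step 4: conclusion.}
Let $\mc D$ be $(0,K)$ if $0<y_0<1$, $[\rho_a,K)$ if $y_0=0$, and $(0,\rho_b]$ if $y_0=1$. Take $[r_1,r_2]\subset\mc U\cap\mc D$ and $x=y_0+v\delta$. We have $h(t_0+\delta,x)=h(t_0,y_0)+\delta(\gamma+uv)+o(\delta)$. By \eqref{vshape} and Lemma \ref{price}(a), with $z=y_0$ and a large $M$, the box $Q(t_0+\delta,x,\delta)$ has the price $\delta\int_{r_1}^{r_2}(J-\ell)\,d\theta+o(\delta)$. Thus \eqref{slab} yields
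$$
G\le-\kappa\gamma-\int_{\mc D}(J-\ell)^+d\theta\le-\kappa\gamma-\int_{\mc W}(J-\ell)\,d\theta
$$
for every window $\mc W\subset\mc D$.

If $0<y_0<1$, let $\mc W$ be the window $u$. The right hand side is then $-\Theta(u)\le\Lambda$. If $y_0\in\{0,1\}$, then $\ell\equiv\gamma$, and $\mc W=[\rho_a,\rho_b]$ makes it equal to $\Lambda$. Since an extremal trajectory exists, $G\le\Lambda$, and \eqref{tipineq} follows from \eqref{Gineq}.

If equality holds in \eqref{tipineq}, then $G=\Lambda$ and $h$ is extremal. The case \eqref{easy} cannot occur, and all the inequalities of this step are equalities. So $J\ge\ell$ on $\mc W$ and $J\le\ell$ on $\mc D\setminus\mc W$. This gives (i), (ii) or (iii), according to the position of $y_0$.
\end{proof}

\subsection{Two lower estimates}\label{sslow}

When combined with the exact identity of Corollary \ref{expid}, the upper estimates above yield lower estimates.

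\begin{lemma}\label{lowb}
Let $r_*<r<K$, and start the $(\rho_a,r)$-process from $ry$. For all $\delta,\varepsilon>0$,
$$
\liminf_{N\to\infty}\frac1N\log\bb P\big[h^N_\delta\ge ry+\delta J(r)-\varepsilon\big]\ge-\delta\,i_a(J(r))\,.
$$
The same holds for $0<r<r_*$ and the $(r,\rho_b)$-process, with $i_b$ in place of $i_a$.
\end{lemma}

\begin{proof}
If $r\ge\rho_a$, use Lemmas \ref{mono} and \ref{lln}. Otherwise, let $\lambda',\Lambda'$ be the constants of the $(\rho_a,r)$-process. Start it from $\nu^0$ and weight its law by $\exp\{\lambda'H_{\delta N}(0)\}$. By Corollary \ref{expid}, the total mass is $e^{\Lambda'\delta N}$, and under the normalized weighted law the final increments are i.i.d.\ with law $\nu_r$. Now
$$
\lambda'j-i_a(j)-\Lambda'=-\int_r^{\rho_a}(J-j)^+d\theta-\int_{r_*}^r(j-J)^+d\theta
$$
is negative except at $j=J(r)$. By Lemmas \ref{laplace} and \ref{bdry}, under the weighted law $h^N_0\to ry$ and $h^N(\delta,0)\to\delta J(r)$ in probability. Hence $h^N_\delta\to ry+\delta J(r)$ as well.

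Removing the weight, we see that this behavior has probability at least $\exp\{-N\delta(\lambda'J(r)-\Lambda')-o(N)\}$, and $\lambda'J(r)-\Lambda'=i_a(J(r))$. Lemma \ref{mono} allows us to replace the initial profile by $ry$. The right boundary is treated in the same way, starting from $\nu^N$.
\end{proof}

Now let $\rho_a<\rho_b$, and let $[r_1,r_2]$ be a window of mean $u$. We consider two situations:
\begin{itemize}
\item[(A)] $0<z<1$ and $v=v(u)$, for times $t$ such that $0<z+vt<1$;
\item[(B)] $z=1$, $v=0$, $[r_1,r_2]=[\rho_a,\rho_b]$ and $J(\rho_a)\le J(\rho_b)$.
\end{itemize}
In both, set $\gamma=J(r_1)-v(u-r_1)$ and
$$
V_t(y)=t(\gamma+uv)+\max_{i=1,2}r_i(y-z-vt)\,.
$$
In (A) we have $\gamma=\ell_u(u)$ and $V_t=\max_i\{r_i(y-z)+tJ(r_i)\}$. In (B) we have $V_t=\rho_a(y-1)+tJ(\rho_a)$. We call $z+vt$ the \emph{tip} of $V_t$.

\begin{lemma}\label{lowt}
Start the $(r_1,r_2)$-process from $V_0$. In both situations, for every $\varepsilon>0$,
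$$
\liminf_{N\to\infty}\frac1N\log\bb P\big[\|h^N_\delta-V_\delta\|_\infty\le\varepsilon\big]\ge-\delta\{\Theta(u)-\kappa\gamma\}\,.
$$
\end{lemma}

\begin{proof}
Let $x=z+v\delta$. Start the process from $\nu^{\lfloor xN\rfloor}$ and weight its law by $e^{-\kappa H_{\delta N}(\lfloor xN\rfloor)}$. By Corollary \ref{expid}, the total mass is $e^{-\Theta(u)\delta N}$, and under the normalized weighted law the final profile converges to $V_\delta$ modulo constants.

For $y\in[0,1]$, write $\mc I_y(h)=\int_0^ys(h'|r_1)+\int_y^1s(h'|r_2)$. By Mogulskii's theorem \cite[Theorem 5.1.2]{DZ}, the initial profile has rate function $\mc I_x$ on $\{h(x)=0\}$. By Lemma \ref{laplace}, the weighted law concentrates near the trajectories satisfying
\begin{equation}\label{conc}
-\kappa h(\delta,x)-\mc I_x(h_0)-I_\delta(h)+\Theta(u)\delta\ge0\,.
\end{equation}

Since $s(\rho|r_1)-s(\rho|r_2)=\kappa(\rho-u)$, we have $\mc I_x(h_0)+\kappa\{L_u(h_0)+ux\}=\min_y\mc I_y(h_0)$. Apply Proposition \ref{tip} to the $(r_1,r_2)$-process, for which $m=u$, and use $L_u(h_\delta)\le h(\delta,x)-ux$. The left hand side of \eqref{conc} is then at most $-\min_y\mc I_y(h_0)\le0$. So equality holds throughout. This means that $h_0$ has slope $r_1$ to the left of some point and slope $r_2$ to its right, that $x$ minimizes $h_\delta-uy$, and that \eqref{tipineq} is an equality.

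Consider the curve of Proposition \ref{tip} which ends at $x$. In (A) it is $z+vt$, by (i). In (B) it is nonincreasing, because $v(u)\le0$, so it is identically $1$. In both cases $L'=\gamma$. Hence $h_0-V_0$ and $h_\delta-V_\delta$ equal the same constant.

Finally, remove the weight and divide by the probability of the initial profile. For some initial states whose profiles converge to $h_0$, the process ends near $h_\delta$ with probability at least
$$
\exp\big\{N\big(-\Theta(u)\delta+\kappa h(\delta,x)+\mc I_x(h_0)\big)-o(N)\big\}=e^{-N\delta(\Theta(u)-\kappa\gamma)-o(N)}\,.
$$
Lemma \ref{mono} completes the proof.
\end{proof}

\subsection{The static rate function}

The map $\eta(x)\mapsto K-\eta(N+1-x)$ turns the model into another one satisfying (C1)--(C4). The new model has rates $c(K-n',K-n)$, flux $J(K-r)$ and reservoirs $(K-\rho_b,K-\rho_a)$, and formulas \eqref{Sfan} and \eqref{Sshock} transform accordingly. We may therefore assume from now on that
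$$
\rho_b<r_*\ \text{ in the fan regime},\qquad J(\rho_a)\le J(\rho_b)\ \text{ in the shock regime}.
$$
Then $\bar\rho=\min\{\rho_a,r_*\}$ in the first case, and $m\le\hat m$ in the second.

For $h\in\mc H$, define
$$
\mc S(h)=\int_0^1s(h')\,dy-\theta_bh(1)+\theta_ah(0)\,,\qquad W_0(h)=\mc S(h)-S(h')\,.
$$
We call $h$ \emph{stationary} if $h'$ is a stationary profile.

\begin{lemma}\label{W0}
In the fan regime,
$$
W_0(h)=\int_{\rho_b}^{\rho_a}L_{\hat r}(h)\,d\theta+C_*
$$
for a constant $C_*$. In the shock regime,
$$
W_0(h)=-\kappa L_{\hat m}(h)-\Phi(\theta_a)-\kappa\hat m\,.
$$
In both regimes $S\ge0$, and $S$ vanishes exactly at the stationary profiles.
\end{lemma}

\begin{proof}
In the shock regime, expand the relative entropies in \eqref{Sshock} and use $\Phi(\theta_b)-\Phi(\theta_a)=\kappa m$. The zeros of $S$ can be read from \eqref{Sshock}.

In the fan regime, associate to $F$ the nonincreasing family $y_r=|\{F>r\}|$. By Fubini's theorem,
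$$
\mc S(h)-\int_{\rho_b}^{\rho_a}\{h(y_r)-\hat ry_r\}\,d\theta=\int_0^1\{s(h'|F)+k(F)\}\,dy+C_*\,,
$$
where $C_*$ depends neither on $h$ nor on $F$. The smallest minimizer of $h-\hat ry$ is nonincreasing in $r$, so taking the supremum over $F$ gives the formula. The choice $F\equiv\bar\rho$ shows that $S(\rho)\ge\int s(\rho|\bar\rho)$. When $h'\equiv\bar\rho$, the minimizers are $y_r=1$ for $r<\bar\rho$ and $y_r=0$ for $r>\bar\rho$. This choice of $F$ is then optimal, and $S(\bar\rho)=0$.
\end{proof}

Regard $N^{-1}\log f_N$ as a function on $\mc H$. By Corollary \ref{eigen}, these functions are $|\lambda|$-Lipschitz up to an error $O(1/N)$. Since $\mu_N$ is a probability measure, they are uniformly bounded on the compact set $\{h(0)=0\}$. Every subsequence therefore has a uniformly convergent subsequence. Let $W$ be a limit.

The function $W$ is Lipschitz and satisfies $W(h+a)=W(h)+\lambda a$. It is nondecreasing in the fan regime and nonincreasing in the shock regime. Applying Mogulskii's theorem and Varadhan's lemma to $\sum_\eta\mu_N(\eta)=1$, we get
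\begin{equation}\label{norm}
\max_{h\in\mc H}\{W(h)-\mc S(h)\}=0\,.
\end{equation}

The identity $P_{TN}f_N=e^{\Lambda TN}f_N$ has two consequences. First, by Lemma \ref{laplace}, for every $h_0\in\mc H$ and $T>0$ there is a trajectory $h\in\mc P_T$ starting from $h_0$ such that
\begin{equation}\label{dpu}
W(h_0)\le W(h_T)-I_T(h)-\Lambda T\,.
\end{equation}
Second, if the process started from $h_0$ satisfies $W(h^N_\delta)\ge w$ with probability at least $e^{-qN-o(N)}$, then
\begin{equation}\label{dpl}
W(h_0)\ge w-q-\Lambda\delta\,.
\end{equation}

The difference $D=W-W_0$ is continuous and is unchanged when a constant is added to $h$. Our aim is to prove that it vanishes.

\section{Large Deviations}

\subsection{Lower Bound}

We show that
\begin{equation}\label{lower}
D(h)\ge D(\bar h)\qquad\text{for every $h\in\mc H$ and every stationary $\bar h$.}
\end{equation}
To do so, we drive the reversed process from $h$ to $\bar h$.

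\begin{lemma}\label{follow}
In the fan regime, let $b\in C^1([0,T]\times[0,1])$ satisfy $0<\partial_yb<K$ and $0<\partial_tb\le J(\partial_yb)$. Then
$$
W(b_0)\ge W(b_T)-\Lambda T-\int_0^T\big\{i_a(\partial_tb(t,0))+i_b(\partial_tb(t,1))\big\}\,dt\,.
$$
\end{lemma}

\begin{proof}
We first adjust the slopes at the boundaries. Define continuous functions $r_a(t)\ge r_*\ge r_b(t)$ by $J(r_a)=\partial_tb(t,0)$ and $J(r_b)=\partial_tb(t,1)$. By concavity, $J\ge\partial_tb(t,0)$ between $\partial_yb(t,0)$ and $r_a(t)$.

Fix a small $\varepsilon>0$, and choose a $C^1$ function $d(t)$ within $\varepsilon$ of $r_a(t)-\partial_yb(t,0)$. Add to $b$ the term $\alpha\,d(t)\chi(y/\alpha)$, where $\chi$ is $C^1$ and $\chi'$ decreases from $1$ to $0$ on $[0,1]$ and vanishes afterwards. Make the analogous change at $y=1$. For small $\alpha$ we obtain a $C^1$ function $\tilde b$ within $\varepsilon$ of $b$, such that
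$$
0<\partial_y\tilde b<K\,,\qquad\partial_t\tilde b\le J(\partial_y\tilde b)+O(\varepsilon)\,,
$$
and whose slopes at the boundaries are within $\varepsilon$ of $r_a$ and $r_b$. Here and below, the constants in $O(\cdot)$ do not depend on $\varepsilon$, $\alpha$, $t$ or $\delta$.

Take $M$ larger than $i_a(J(r_*))+i_b(J(r_*))+1$. Start the process from $\tilde b_t$ and run it for a short time $\delta$. We compare it locally with finitely many processes driven by the same clocks.
\begin{itemize}
\item Let $y_i=i\delta$ be at distance more than $(C+1)\delta$ from the boundaries. On $[y_i-\delta,y_i+\delta]$, use the process of Lemma \ref{lln} with $r=\partial_y\tilde b(t,y_i)$.
\item Within distance $(C+2)\delta$ of the left boundary, use the process of Lemma \ref{lowb} with some $r>r_*$ within $\varepsilon$ of $r_a(t)$. Proceed likewise on the right.
\end{itemize}
Each comparison process starts from a line. On the relevant domain of dependence, this line lies below $\tilde b_t$ once it has been lowered by $O(\varepsilon\delta)+o(\delta)$.

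Consider the events that each of these processes ends above its initial line raised by $\delta J(r)-\varepsilon\delta$. By Lemma \ref{mono}, they are increasing in the up rings and decreasing in the down rings. By the Harris inequality for Poisson processes \cite[Theorem 20.4]{LP}, such events are positively correlated. So they all occur with probability at least
$$
\exp\big\{-N\delta\big[i_a(J(r_a(t)))+i_b(J(r_b(t)))+O(\varepsilon)\big]-o(N)\big\}\,.
$$
By the choice of $M$, this bound is unaffected if we also exclude chains of length $C\delta N-2$. On the resulting event, $h^N_\delta\ge\tilde b_{t+\delta}-O(\varepsilon\delta)-o(\delta)$. Since $W$ is nondecreasing, \eqref{dpl} gives
$$
W(\tilde b_t)\ge W(\tilde b_{t+\delta})-\delta\big\{\Lambda+i_a(J(r_a(t)))+i_b(J(r_b(t)))+O(\varepsilon)\big\}-o(\delta)\,,
$$
uniformly in $t$. Sum over the time steps, then let $\delta\downarrow0$ and $\varepsilon\downarrow0$.
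\end{proof}

\begin{proof}[Proof of \eqref{lower} in the fan regime]
Given $h$, define
$$
b(t,y)=\max_{\hat\rho_a\le r\le\hat\rho_b}\{L_r(h)+ry+tJ(r)\}\,.
$$
We have $b_0\le h$, and $L_r(b_0)=L_r(h)$ for $r\in[\hat\rho_a,\hat\rho_b]$. Hence $D(h)\ge D(b_0)$.

The function $L_r(h)$ is concave in $r$, so for $t>0$ the maximizer $r(t,y)$ is unique and continuous. Thus $b$ is $C^1$ for $t>0$, with $\partial_yb=r(t,y)$ and $\partial_tb=J(r(t,y))$. Write $r^-=r(t,0)$ and $r^+=r(t,1)$. Since $L_r(h)$ is nonincreasing in $r$ and $L_r(h)+r$ is nondecreasing,
\begin{equation}\label{slopes}
r^-\le\max\{r_*,\hat\rho_a\}\,,\qquad r^+\ge r_*\,.
\end{equation}

For almost every $t$, the time derivative of $L_r(b_t)$ is the value of $\partial_tb$ at a minimizer of $b_t-ry$. It equals $J(r^-)$ if $r<r^-$, $J(r^+)$ if $r>r^+$, and $J(r)$ otherwise. By Lemma \ref{W0} and \eqref{slopes},
\begin{align*}
\frac d{dt}W_0(b_t)-\Lambda&=\int_{\{r<\rho_a,\ \hat r<r^-\}}\{J(r^-)-J\}\,d\theta+\int_{\{r>\rho_b,\ \hat r>r^+\}}\{J(r^+)-J\}\,d\theta\\
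&=i_a(J(r^-))+i_b(J(r^+))\,.
\end{align*}
By Lemma \ref{follow} and continuity at $t=0$, the function $D(b_t)$ is nonincreasing. As $t\to\infty$, the slope $r(t,y)$ converges uniformly to $\bar r=\max\{r_*,\hat\rho_a\}$. Therefore $D(h)\ge D(\bar ry)$. If $\rho_a\ge r_*$, then $\bar r=\bar\rho$ and \eqref{lower} is proved.

If $\rho_a<r_*$, then $\bar r=\hat\rho_a$, and it remains to bring the slope down to $\bar\rho=\rho_a$. Let $\xi$ solve $\xi'=J(\rho_a)-J(\xi)$ with $\xi(0)\in(\rho_a,\hat\rho_a)$, so that $\xi(t)\downarrow\rho_a$. The function
$$
b(t,y)=tJ(\rho_a)-\xi(t)(1-y)
$$
satisfies the hypotheses of Lemma \ref{follow}, and now $i_a\equiv0$. All the minima in $W_0(b_t)$ are attained at $y=1$, so
$$
\frac d{dt}W_0(b_t)=\lambda J(\rho_a)=\Lambda+i_b(J(\rho_a))\,.
$$
Again $D(b_t)$ is nonincreasing. Let $t\to\infty$ and then $\xi(0)\uparrow\hat\rho_a$.
\end{proof}

\begin{proof}[Proof of \eqref{lower} in the shock regime]
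Let $\omega_z(y)=K(y-z)^+$ and $w(z)=W(\omega_z)$. If $z$ minimizes $h-\hat my$, then $h\le h(z)+\omega_z$, and these two profiles have the same value of $W_0$. Hence
\begin{equation}\label{wedge}
D(h)\ge D(\omega_z)=w(z)-\kappa\hat mz+\Phi(\theta_a)+\kappa\hat m\,.
\end{equation}

We now iterate Lemma \ref{lowt}. In situation (A) or (B), and for small $a>0$, let $Y_t$ be the set of $y\in[0,1]$ such that
$$
-a-tJ'(r_1)\le y-z\le a-tJ'(r_2)\,,
$$
the second inequality being omitted in (B). This interval contains all the points of $[0,1]$ within distance $a$ of the tip. Let $U_t$ be the largest element of $\mc H$ which equals $V_t$ on $Y_t$. Assume either that $Y_t\subset(0,1)$ for $t\le T$, or that $[r_1,r_2]=[\rho_a,\rho_b]$ and $v=0$. We claim that
\begin{equation}\label{move}
W(U_0)\ge W(U_T)-T\{\Lambda+\Theta(u)-\kappa\gamma\}\,.
\end{equation}

Indeed, take $M>\Theta(u)-\kappa\gamma+1$ and $\delta$ much smaller than $a/C$, and start the process from $U_t$. By finite speed of propagation and Lemma \ref{lowt}, we have $h^N_\delta\le V_{t+\delta}+\varepsilon$ within distance $a/2$ of the tip, with probability at least $e^{-N\delta(\Theta(u)-\kappa\gamma)-o(N)}$.

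Every other point of $Y_{t+\delta}$ is reached from $Y_t$ by an $r_1$-characteristic lying to the left of the tip, or by an $r_2$-characteristic lying to its right. By our assumption these segments stay in $[0,1]$: in the second alternative they move away from the tip. By Lemmas \ref{laplace} and \ref{sub}, the same inequality holds at all such points, except with superexponentially small probability. It implies $h^N_\delta\le U_{t+\delta}+\varepsilon$ on $[0,1]$. Since $W$ is nonincreasing, \eqref{dpl} gives \eqref{move} for one time step, and we sum over the steps.

Note that $\|U_0-\omega_z\|_\infty\le Ka$ and $U_T\le T(\gamma+uv)+\omega_{z+vT}$. Letting $a\downarrow0$ in \eqref{move}, we get for $0<z<1$, $v=v(u)$ and small $T$
$$
w(z)\ge w(z+vT)-\kappa uvT+T\{\Theta(m)-\Theta(u)\}\,.
$$
If $u>\hat m$, then $v>0$ and $\Theta(u)<\Theta(m)$, so the continuous function $w(z)-\kappa uz$ is nonincreasing. Letting $u\downarrow\hat m$ shows that $D(\omega_z)$ is nonincreasing in $z$. On the coexistence line we may also let $u\uparrow m$, which shows that $D(\omega_z)$ is constant.

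Finally, let $\bar h$ be stationary, with its step at $z$ and $\bar h(z)=0$. Thus $z=1$ off the coexistence line. On that line we may assume $z>0$, by continuity. Apply \eqref{move} with $[r_1,r_2]=[\rho_a,\rho_b]$, $v=0$ and $\gamma=J(\rho_a)$. For large $T$ we have $U_T=\bar h+TJ(\rho_a)$, and the terms proportional to $T$ cancel. Letting $a\downarrow0$ gives $w(z)\ge W(\bar h)$. Since $W_0(\omega_z)=W_0(\bar h)$, we get $D(\omega_z)\ge D(\bar h)$. Together with \eqref{wedge} and the previous paragraph, this proves \eqref{lower}.
\end{proof}

\subsection{Upper Bound}

We show that
\begin{equation}\label{upper}
W\le W_0\,.
\end{equation}
Here we follow the scheme of \cite{F}. We start a long trajectory satisfying \eqref{dpu} from a profile at which $W$ exceeds a test functional the most, and prove that it approaches a stationary profile from one side. Continuity and monotonicity then transfer the excess to that stationary profile, where \eqref{norm} controls it.

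\begin{proof}[Proof of \eqref{upper} in the fan regime]
Let $y_r=1$ for $r<r_*$ and $y_r=0$ for $r>r_*$, and set
$$
\Psi(h)=\int_{\rho_b}^{\rho_a}\{h(y_r)-\hat ry_r\}\,d\theta+C_*\,.
$$
At stationary $h$ we have $\Psi=W_0=\mc S$. We first prove that $W\le\Psi$.

By Lemma \ref{bdry}, every trajectory of finite cost satisfies
\begin{equation}\label{defect}
\Psi(h_T)-\Psi(h_0)-I_T(h)-\Lambda T\le-\int_0^T\{\Delta_a(j_a)+\Delta_b(j_b)\}\,dt\,,
\end{equation}
where
$$
\Delta_a(j)=\int_{\{r_*<r<\rho_a\}}(J-j)^+d\theta\,,\qquad
\Delta_b(j)=\int_{\rho_b}^{\bar\rho}(J-j)^+d\theta+\int_{\bar\rho}^{r_*}(j-J)^+d\theta\,.
$$
Among the values $j\le J(r_*)$, the function $\Delta_b$ vanishes only at $J(\bar\rho)$. The same is true of $\Delta_a$ if $\rho_a>r_*$.

Let $h_0$ maximize $W-\Psi$, and let $h$ satisfy \eqref{dpu}. By \eqref{defect}, $h_T$ is also a maximizer and $j_b=J(\bar\rho)$ almost everywhere. If $\rho_a>r_*$, the same holds for $j_a$.

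For $r<\bar\rho$ and $T\ge1/J'(r)$, the $r$-characteristic through $(T,y)$ comes from the right boundary. Since $J(r)<j_b$, Lemma \ref{sub} gives
$$
h(T,y)\le h(T,1)-r(1-y)\,.
$$
If $\rho_a>r_*$, we get in the same way $h(T,y)\le h(T,0)+ry$ for $r>\bar\rho$ and large $T$.

Let $T\to\infty$ along a subsequence, working modulo constants. We obtain a maximizer $h_\infty$ lying below the line $\bar h(y)=h_\infty(1)-\bar\rho(1-y)$. If $\rho_a>r_*$, the two bounds also force $h_\infty(0)=\bar h(0)$. Thus $\Psi(\bar h)=\Psi(h_\infty)$ and $W(\bar h)\ge W(h_\infty)$. By \eqref{norm},
$$
\max(W-\Psi)\le W(\bar h)-\mc S(\bar h)\le0\,.
$$

Now let $h_0$ be arbitrary, and let $h$ satisfy \eqref{dpu}. For $r\in[\rho_b,\rho_a]$ with $r\neq r_*$, let $y_r(t)$ start at the smallest minimizer of $h_0-\hat ry$, follow the $\hat r$-characteristic until it reaches $y_r$, and then stay there. While it moves, $h-\hat ry$ grows along it at rate at most $J(\hat r)=J(r)$. Afterwards it grows at rate $j_a$ if $r>r_*$, and $j_b$ if $r<r_*$. Integrating in $d\theta$ and using Lemma \ref{bdry}, we obtain
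$$
\int_{\rho_b}^{\rho_a}\{h(T,y_r(T))-\hat ry_r(T)\}\,d\theta+C_*\le W_0(h_0)+\Lambda T+I_T(h)\,.
$$
The left hand side differs from $\Psi(h_T)$ by at most $K$ times the $d\theta$-measure of $\{r\in[\rho_b,\rho_a]:T|J'(\hat r)|<1\}$, which vanishes as $T\to\infty$. Since $W(h_T)\le\Psi(h_T)$, inequality \eqref{dpu} gives $W(h_0)\le W_0(h_0)$.
\end{proof}

\begin{proof}[Proof of \eqref{upper} in the shock regime]
Take $u=m$ on the coexistence line, and $m<u<\hat m$ otherwise. Let $h_0$ maximize $W+\kappa L_u$, and let $h$ satisfy \eqref{dpu}. By \eqref{tipineq}, $h_T$ is also a maximizer, and \eqref{tipineq} is an equality.

Off the coexistence line, only case (iii) of Proposition \ref{tip} is possible. On that line, $v(u)=0$ and $\ell_u\equiv J(\rho_a)$. In either case the curve is at rest at some point $z$, and $L'=J(\rho_a)$. Off the coexistence line, $z=1$.

We have $\kappa J(u)>\Theta(u)\ge\Theta(m)\ge\kappa J(\rho_a)$, so $J>J(\rho_a)$ on $(\rho_a,u]$. Fix $r\in(\rho_a,u)$, and consider on $[0,T]\times[0,z-\varepsilon]$ the function
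$$
\beta(t,y)=uy+L(t)+\frac tT(r-u)(y-z)-K\varepsilon\,.
$$
Its slope lies in $[r,u]$. If $T$ is large, depending only on $r$ and $u$, then $\partial_t\beta<J(\partial_y\beta)$. Moreover, $\beta<h$ at $t=0$ and at $y=z-\varepsilon$. Lemma \ref{touch} excludes a first touching point, even at $y=0$, because $\partial_y\beta>\rho_a$. Letting $\varepsilon\downarrow0$, we get
$$
h(T,y)\ge h(T,z)+r(y-z)\qquad\text{for }y\le z\,.
$$
On the coexistence line, the same argument gives this inequality for $y\ge z$ and $r\in(u,\rho_b)$.

Let $T\to\infty$ along a subsequence, normalizing $h(T,z)=0$. We obtain a point $z$ and a maximizer $h_\infty$ which lies above the stationary function $\bar h=\max\{\rho_a(y-z),\rho_b(y-z)\}$ and touches it at $z$. Both functions have $L_u=-uz$, and $W(\bar h)\ge W(h_\infty)$. By \eqref{norm},
$$
\max(W+\kappa L_u)\le\mc S(\bar h)-\kappa uz=-\Phi(\theta_a)-\kappa\{(1-z)m+zu\}=-\Phi(\theta_a)-\kappa u\,,
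$$
since $z=1$ or $u=m$. Let $u\uparrow\hat m$ if $m<\hat m$, and compare with Lemma \ref{W0}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
By \eqref{norm}, there is $\bar h$ with $W(\bar h)=\mc S(\bar h)$, that is, $D(\bar h)=S(\bar h')$. Since $D\le0$ by \eqref{upper} and $S\ge0$, the function $\bar h$ is stationary and $D(\bar h)=0$. By \eqref{lower}, $D\equiv0$.

Every limit point of $N^{-1}\log f_N$ therefore equals $W_0$, and the whole sequence converges uniformly. We have
$$
E(h')=-W_0(h)-\theta_bh(1)+\theta_ah(0)\,,
$$
so $E$ is continuous by Lemma \ref{W0}, and the convergence is exactly \eqref{point}.

By Mogulskii's theorem, under the product measure with marginals proportional to $\nu$, the profile $\rho^\eta$ satisfies a large deviation principle with rate function $\int s(\rho)+\Phi(0)$. By \eqref{point}, the density of $\mu_N$ with respect to that measure is $\exp\{N(\Phi(0)-E(\rho^\eta))+o(N)\}$, uniformly in $\eta$. Varadhan's lemma then gives the large deviation principle with rate function $\int s(\rho)+E(\rho)=S(\rho)$.
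\end{proof}

\begin{thebibliography}{99}

\bibitem{B1} C. Bahadoran, A quasi-potential for conservation laws with boundary conditions, arXiv:1010.3624.

\bibitem{B2} C. Bahadoran, Hydrodynamics and hydrostatics for a class of asymmetric particle systems with open boundaries, Comm. Math. Phys. 310 (2012).

\bibitem{BD} T. Bodineau, B. Derrida, Current large deviations for asymmetric exclusion processes with open boundaries, J. Stat. Phys. 123 (2006).

\bibitem{BG} T. Bodineau, G. Giacomin, From dynamic to static large deviations in boundary driven exclusion particle systems, Stochastic Process. Appl. 110 (2004).

\bibitem{BZ} W. Bryc, P. Zatitskii, A two-line representation of stationary measure for open TASEP, Electron. J. Probab. 29 (2024).

\bibitem{C} C. Cocozza-Thivent, Processus des misanthropes, Z. Wahrsch. Verw. Gebiete 70 (1985).

\bibitem{DZ} A. Dembo, O. Zeitouni, Large Deviations Techniques and Applications, 2nd ed., Springer, 1998.

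\bibitem{Der} B. Derrida, Non-equilibrium steady states: fluctuations and large deviations of the density and of the current, J. Stat. Mech. (2007), P07023.

\bibitem{DLS} B. Derrida, J. L. Lebowitz, E. R. Speer, Exact large deviation functional of a stationary open driven diffusive system: the asymmetric exclusion process, J. Stat. Phys. 110 (2003).

\bibitem{EJS} E. Emrah, C. Janjigian, T. Sepp\"al\"ainen, Optimal-order exit point bounds in exponential last-passage percolation via the coupling technique, Probab. Math. Phys. 4 (2023).

\bibitem{F} J. Farfan, Static large deviations of boundary driven exclusion processes, arXiv preprint, 2009.

\bibitem{FW} M. I. Freidlin, A. D. Wentzell, Random Perturbations of Dynamical Systems, 2nd ed., Springer, 1998.

\bibitem{HY} M. Hegde, Z. Yang, Large deviation principle for the stationary measures of open asymmetric simple exclusion processes, arXiv:2412.12026.

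\bibitem{J} L. Jensen, Large deviations of the asymmetric simple exclusion process in one dimension, Ph.D. thesis, New York University, 2000.

\bibitem{LS} B. Landon, P. Sosoe, Tail estimates for the stationary stochastic six vertex model and ASEP, arXiv preprint, 2023.

\bibitem{LP} G. Last, M. Penrose, Lectures on the Poisson Process, Cambridge University Press, 2017.

\bibitem{LSp} J. L. Lebowitz, H. Spohn, A Gallavotti--Cohen-type symmetry in the large deviation functional for stochastic dynamics, J. Stat. Phys. 95 (1999).

\bibitem{QT} J. Quastel, L.-C. Tsai, Hydrodynamic large deviations of TASEP, Comm. Pure Appl. Math. 78 (2025).

\bibitem{R} E. M. Rains, A mean identity for longest increasing subsequence problems, arXiv:math/0004082.

\bibitem{SY} D. Schmid, Z. Yang, Sharp approximations for the stationary measures of the open ASEP I--III, arXiv:2610.37639, 2610.37636, 2610.37620.

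\bibitem{V} S. R. S. Varadhan, Large deviations for the asymmetric simple exclusion process, Adv. Stud. Pure Math. 39 (2004).

\end{thebibliography}

\end{document}
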